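# The Burrows–Wheeler transform has O(z log n) runs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $r$ be the number of runs in the Burrows–Wheeler transform (BWT) of a word of length $n$. Let $z$ be the number of its LZ77 phrases, and let $\gamma\le z$ be the size of its smallest string attractor. Kempa and Kociumaka proved that $r=O(z\log^2 n)$, while the largest known ratio $r/z$ is of order $\log n$. We close this gap by proving that $r=O(\gamma\log n)$ over every alphabet. The bound is optimal for every order of magnitude of $\gamma$ up to $n/\log n$.

It follows that reversing a word, editing one letter, or reordering the alphabet multiplies $r$ by at most $O(\log n)$. Each of these three bounds matches a known lower bound. The proof uses the convexity of co-lexicographically ordered factors to turn the counting of runs into a covering problem in the plane.

## 1. Introduction

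The number $r$ of equal-letter runs in the BWT [5] governs the size of the run-length BWT and of the text indexes built on it. We compare it with three other measures of a word $T$ of length $n$ (see the survey [18]).

- $z$ is the least number of phrases in a factorization of $T$ in which each phrase is a single letter or also occurs starting at an earlier position. The greedy LZ77 parsing attains it.
- $\gamma$ is the least size of a *string attractor* [15], that is, a set of positions such that every nonempty substring has an occurrence containing one of them.
- $\delta=\max_k d_k/k$, where $d_k$ is the number of distinct substrings of length $k$.

They satisfy $\delta\le\gamma\le z$. All logarithms are in base 2.

### Previous results

Kempa and Kociumaka [14] proved

$$r=O\Big(z\log z\cdot\max\Big\{1,\log\frac{n}{z\log z}\Big\}\Big)\subseteq O(z\log^2 n).$$

They proved the same bound with $\delta$ in place of $z$, and showed that the bound in terms of $\delta$ is tight. For $z$ and $\gamma$, the largest known separation is a single logarithm: de Bruijn words have $r=\Omega(z\log n)$ (see [18]). To our knowledge, the upper bound has not been improved since. It is still the bound used in recent work [3, 21].

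The same gap appears in three related problems.

| Worst-case ratio | Known lower bound | Previous upper bound | This paper |
|---|---|---|---|
| $r/z$ and $r/\gamma$ | $\Omega(\log n)$ [18] | $O(\log^2 n)$ [14] | $O(\log n)$ |
| $r$ after/before reversal | $\Omega(\log n)$ [10, 3] | $O(\log^2 n)$ [14, 3] | $O(\log n)$ |
| $r$ after/before one edit | $\Omega(\log n)$ [10, 11] | $O(\log r\log n)$ [1] | $O(\log n)$ |
| $r$ under two alphabet orders | $\Omega(\log n)$ [4] | $O(\log^2 n)$ [4] | $O(\log n)$ |

The reversal gap was posed as an open question by Giuliani et al. [10], and it remains in the 2026 table of Bannai et al. [3].

### New results

**Theorem 1.** Every word of length $n\ge2$, over any ordered alphabet, satisfies $r=O(\gamma\log n)$. In particular, $r=O(z\log n)$.

The implied constant is absolute, and the theorem holds with or without an end marker. We prove it for collections of cyclic words (Theorem 4), so it also covers the extended BWT.

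**Corollary 2.** Let $T$ have length $n\ge2$.

- (a) The reversal $T^R$ satisfies $r(T^R)=O(r(T)\log n)$.
- (b) The values of $r(T)$ under any two alphabet orders are within a factor $O(\log n)$.
- (c) If $S$ is a concatenation of $k$ pieces, each a substring of $T$ or a single letter, then $r(S)=O\big((r(T)+k)\log(n+|S|)\big)$. In particular, one insertion, deletion or substitution multiplies $r$ by $O(\log n)$.
- (d) The bijective BWT of $T$ has $O(z\log n)$ runs.

Part (d) improves the $O(z\log^2n)$ bound of Badkobeh, Bannai and Köppl [2].

**Theorem 3.** For all sufficiently large $n$ and all $1\le k\le n/\log n$, some word of length $n$ over four letters, ending in a unique end marker, has

$$\gamma=O(k),\qquad z=O(k+\log n),\qquad r=\Omega(k\log n).$$

So Theorem 1 is optimal throughout the ranges $1\le\gamma\le n/\log n$ and $\log n\le z\le n/\log n$. By the lower bound in [14], $\gamma$ cannot be replaced by $\delta$.

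### Approach and credit

Our use of intervals resembles the principle behind the co-lexicographic theory of automata of Cotumaccio, D'Agostino, Policriti and Prezza [6], which extends Wheeler graphs [9]. If states are ordered co-lexicographically by the words that reach them, then the states reached by paths with a given label form a convex set. Counting problems about words thereby become counting problems about intervals.

In our proof, intervals arise in two totally ordered sets.

- The first is the set of factors of length $D$, which are the states of a de Bruijn graph. Convexity here shows that sharing a rare context forces *nearness in rank*.
- The second is the set of positions near the attractor. Its convex sets are nested or disjoint, and their sizes define a potential.

Kempa and Kociumaka bound the contribution of each of the $\log n$ length scales by $O(z\log z)$, and a single scale can contribute that much. We show that a scale contributes only $O(\gamma)$ plus a constant times the decrease of the potential. The potential starts at $O(\gamma\log\gamma)$. The sum over scales telescopes because the same attractor serves every scale.

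Several ingredients are borrowed. The division into scales and the averaging over cut positions come from [14]. The grid that pairs co-lexicographic and lexicographic ranks is standard in compressed indexing [13]. The alternation count is a form of Wilber's first bound for binary search trees [20]. We also use heavy–light counting, chaining at doubly exponential radii, and the covering argument behind the Hardy–Littlewood maximal inequality. The proof of Theorem 1 is self-contained except for the Fine–Wilf theorem.

## 2. Cyclic collections

Intervals such as $[0,D)$ are sets of integers.

A *collection* $\mathcal T$ is a finite nonempty multiset of nonempty words, each read cyclically. Let $n$ be its total length, and let $T[p]$ be the letter at position $p$. For an integer $i$, the position $p+i$ is computed cyclically within the word containing $p$.

A *factor* is a word $T[p]T[p+1]\cdots T[p+\ell-1]$ with $\ell\ge0$. It may wrap around any number of times. We say that it *ends at* $p+\ell-1$. The empty word $\varepsilon$ ends at every position.

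Sort the positions $p$ lexicographically by the infinite words $T[p..]=T[p]T[p+1]\cdots$, and list the letters $T[p-1]$ in this order. Ties do not affect the list, because by periodicity $T[p..]$ determines all the letters before $p$. The list is the extended BWT [17], and $r(\mathcal T)$ is its number of runs. For a single word this is the usual BWT.

An *attractor of* $\mathcal T$ is a set $\Gamma$ of positions such that every nonempty factor has an occurrence containing a position of $\Gamma$. Let $\gamma^\circ(\mathcal T)$ be the least size of one.

For a single word we have $\gamma^\circ\le\gamma+1$. Indeed, an occurrence that avoids the last position is an ordinary substring, so it suffices to add that position to a string attractor. Theorem 1 therefore follows from the next statement.

**Theorem 4.** Every collection of total length $n\ge2$ satisfies $r(\mathcal T)=O(\gamma^\circ(\mathcal T)\log n)$.

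Sections 3–6 prove Theorem 4.

## 3. Alternations of a point set

This section does not involve words. Fix a rooted ordered tree whose leaves are numbered $0,\dots,N-1$ from left to right. The leaves below any node form an interval.

Let $P\subseteq[0,N)^2$. A point $(x,y)$ has *column* $x$ and *row* $y$. It is *below* a node if leaf $x$ is in that node's subtree.

For an internal node $\alpha$, the *list of* $\alpha$ consists of the points of $P$ below $\alpha$, sorted by row, with ties broken by column. Colour each point by the child of $\alpha$ that it is below. An *alternation* is a pair of adjacent points in the list with different colours. Let $\mathrm{alt}_\alpha(P)$ be the number of alternations, and put

$$\mathrm{Alt}(P)=\sum_\alpha \mathrm{alt}_\alpha(P).$$

**Lemma 5.** If a nonempty point set $Q$ occupies $C$ columns and $R$ rows, then

$$\mathrm{Alt}(Q)\le 2|Q|\min\{\log C,\;3+\log R\}.$$

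*Proof.* Let $c(\alpha)$ be the number of occupied columns below $\alpha$. At each internal node choose one child maximizing $c$, and call the other children *light*. The parent of a light node $\beta$ has $c$-value at least $2c(\beta)$.

In any list, the points with a given colour and a given row are consecutive. Every alternation involves a light colour, so it lies at one of the two ends of such a block with a light colour. Hence $\mathrm{Alt}(Q)$ is at most twice the number of pairs $(\beta,y)$ such that $\beta$ is light and $Q$ has a point in row $y$ below $\beta$.

Give such a pair the level $i=\lfloor\log c(\beta)\rfloor$. Two distinct light nodes of the same level cannot be ancestor and descendant, so their leaf sets are disjoint. Level $i$ therefore has at most $|Q|$ pairs. It also has at most $C/2^i\le|Q|/2^i$ nodes, and hence at most $R|Q|/2^i$ pairs.

Only levels with $2^{i+1}\le C$ occur, which gives the first bound. The second follows from $\sum_{i\ge0}\min\{1,R/2^i\}\le3+\log R$. ∎

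For an integer $M\ge2$, an *$M$-box* is a set $[aM,(a+1)M)\times[bM,(b+1)M)$ with integers $a,b$. Let $B_P(M)$ be the number of $M$-boxes that meet $P$.

**Lemma 6 (thinning).** Let $Q'\subseteq Q$ be obtained by keeping, in each $M$-box that meets $Q$, one point of smallest column and one point of largest column. Then

$$\mathrm{Alt}(Q)\le \mathrm{Alt}(Q')+36\,|Q|\log M.$$

*Proof.* Call a node *large* if it has at least $M$ leaves, and *small* otherwise. Apply Lemma 5 to the points below each maximal small node. This shows that all small nodes together contribute at most $2|Q|\log M$ to $\mathrm{Alt}(Q)$.

Now let $\alpha$ be large, and split its list for $Q$ into maximal monochromatic blocks. Call a block *lost* if it contains no point of $Q'$. Deleting a monochromatic block reduces the number of alternations by at most two. Shortening a block without emptying it changes nothing. Therefore

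$$\mathrm{alt}_\alpha(Q)\le\mathrm{alt}_\alpha(Q')+2\cdot\#\{\text{lost blocks at }\alpha\}.$$

We count the lost blocks over all large nodes.

*Blocks whose colour is a small node.* Each point is below at most one small node that has a large parent. So there are at most $|Q|$ such blocks in total.

*Blocks whose colour $\beta$ is a large node.* Take a point $p$ of the block, and let $X\times Y$ be its $M$-box. The leaf interval of $\beta$ meets $X$ and has length at least $M=|X|$. Its intersection with $X$ is therefore an initial or a final segment of $X$. So one of the points kept in this box, say $p'$, is also below $\beta$.

The point $p'$ has the same colour as $p$ but lies outside the lost block. All points between $p$ and $p'$ in the list have their rows in $Y$. Hence one end of the block is an alternation whose two points both have rows in $Y$. This is also an alternation at $\alpha$ of the set $Q_Y=\{(x,y)\in Q:y\in Y\}$.

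By Lemma 5, $\sum_Y\mathrm{Alt}(Q_Y)\le2|Q|(3+\log M)$. Each alternation borders two blocks, so there are at most $4|Q|(3+\log M)$ lost blocks of this kind.

Altogether,

$$\mathrm{Alt}(Q)-\mathrm{Alt}(Q')\le 2|Q|\log M+2|Q|+8|Q|(3+\log M)\le36|Q|\log M.\qquad∎$$

**Proposition 7.** Put $M_k=2^{2^k}$. Every nonempty $P$ satisfies

$$\mathrm{Alt}(P)\le 37|P|+144\sum_{k\ge0:\ M_k<N}2^k\,B_P(M_k).$$

*Proof.* Let $K\ge0$ be least with $M_K\ge N$. Put $Q_{-1}=P$. For $0\le k\le K$, obtain $Q_k$ from $Q_{k-1}$ by thinning with $M=M_k$.

Since $Q_{k-1}\subseteq P$, we have $|Q_k|\le2B_P(M_k)$. In particular $|Q_K|\le2$, so $\mathrm{Alt}(Q_K)\le1$. Lemma 6 gives

$$\mathrm{Alt}(P)\le1+36\sum_{k=0}^K2^k|Q_{k-1}|\le1+36|P|+144\sum_{k=0}^{K-1}2^kB_P(M_k).\qquad∎$$

## 4. From BWT runs to alternations

Fix a collection $\mathcal T$ of total length $n\ge2$. A *boundary* is a pair $p,p'$ of positions that are consecutive in the sorted order and satisfy $T[p-1]\ne T[p'-1]$. There are $r(\mathcal T)-1$ boundaries.

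The two infinite words of a boundary are distinct. Let $\lambda$ be the length of their longest common prefix. Then $\lambda<n$. This is immediate if both positions lie in the same word. Otherwise it follows from the Fine–Wilf theorem [8]: infinite words with periods $n_1$ and $n_2$ that agree on their first $n_1+n_2$ letters are equal.

The *scale* of the boundary is the power of two $D$ with $D/2<\lambda+1\le D$. It belongs to

$$\mathcal D=\{1,2,4,\dots,2^{\lceil\log n\rceil}\}.$$

Let $E_D$ be the number of boundaries of scale $D$.

Fix $D$. Let $F_D$ be the set of factors of length $D$, and put $N=|F_D|$. For $u\in F_D$, let $y(u)\in[0,N)$ be its lexicographic rank. Let $x(u)\in[0,N)$ be its co-lexicographic rank, that is, its rank when words are compared from right to left. Define

$$P_D=\{(x(u),y(v)) : u,v\in F_D,\ uv\in F_{2D}\}.$$

For a factor $w$ with $|w|\le D$, put

$$I(w)=\{x(u):w\text{ is a suffix of }u\in F_D\},\qquad J(w)=\{y(v):w\text{ is a prefix of }v\in F_D\}.$$

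Both sets are intervals. This is the convexity property mentioned in the introduction.

We use the tree whose nodes are the factors of length at most $D$. Its root is $\varepsilon$. The children of a factor $\alpha$ with $|\alpha|<D$ are the factors $c\alpha$, ordered by the letter $c$. Its leaves are the words of $F_D$ in co-lexicographic order, and the leaf interval of $\alpha$ is $I(\alpha)$.

**Lemma 8.** $E_D\le 4\,\mathrm{Alt}(P_D)/D$.

*Proof.* Fix a factor $\alpha$ with $|\alpha|<D$. The positions $p$ for which $T[p..]$ begins with $\alpha$ are consecutive in the sorted order.

To each such $p$ assign the point $(x(u),y(v))$, where $u\in F_D$ ends at $p+|\alpha|-1$ and $v$ consists of the next $D$ letters. This point is below $\alpha$ and has colour $T[p-1]\alpha$. Every point of $P_D$ below $\alpha$ arises in this way. The rows of the assigned points are nondecreasing along the sorted order of the positions.

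Consider a boundary of scale $D$ whose two infinite words both begin with $\alpha$. Since $\lambda<D$, its two points lie in different rows. These rows are consecutive among the rows occurring in the list of $\alpha$. The two points have different colours, so the part of the list formed by these two rows contains an alternation.

Different boundaries give different pairs of consecutive rows, and an alternation lies within at most two such pairs. So there are at most $2\,\mathrm{alt}_\alpha(P_D)$ such boundaries.

Now sum over $\alpha$. A boundary of scale $D$ is counted once for each of the $\lambda+1>D/2$ common prefixes of its two words. Hence $E_D\cdot D/2\le2\,\mathrm{Alt}(P_D)$. ∎

## 5. A potential shared by all scales

Fix an attractor $\Gamma$ of $\mathcal T$, and put $\kappa=|\Gamma|\le n$. For a word $w$ and a power of two $D$, define

$$\mu_D(w)=\#\{(q,i)\in\Gamma\times[0,D): w\text{ ends at }q+i\},$$

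$$\nu_D(w)=\#\{(q,i)\in\Gamma\times[-D,2D): w\text{ ends at }q+i\}.$$

We count pairs, even when different pairs name the same position. Clearly $\mu_D\le\mu_{2D}\le\nu_D$.

One can view the pairs as states on paths that spell the text around the attractor. Then $\mu_D(w)$ and $\nu_D(w)$ are the sizes of the co-lexicographic intervals of states reached by $w$. We need two properties of these counts.

**Disjointness.** Suppose that none of $w_1,\dots,w_m$ is a suffix of another. Then no two of them end at the same position, so

$$\sum_j\mu_D(w_j)\le\kappa D,\qquad\sum_j\nu_D(w_j)\le3\kappa D.\tag{1}$$

We apply this to the *suffix-minimal* members of a finite set of words, meaning those with no proper suffix in the set. Every word of the set has a suffix-minimal member as a suffix.

**Domination.** Every $u\in F_D$ has an occurrence containing some $q\in\Gamma$, so $u$ ends at $q+i$ for some $i\in[0,D)$. Distinct words of $F_D$ give distinct pairs $(q,i)$. Hence, for every factor $w$ with $|w|\le D$,

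$$|I(w)|\le\mu_D(w).\tag{2}$$

The same argument at length $2D$ gives $|P_D|=|F_{2D}|\le2\kappa D$.

For $q\in\Gamma$ and $t\ge0$, let $U(q,t)=T[q+1]\cdots T[q+t]$. For $(q,t)\in\Gamma\times[0,D)$, put

$$\rho_D(q,t)=\frac{\nu_D(U(q,t))}{\mu_{2D}(U(q,t+D))},\qquad \Lambda_D=\sum_{(q,t)\in\Gamma\times[0,D)}\log\rho_D(q,t).$$

The ratio $\rho_D(q,t)$ measures how much rarer $U(q,t)$ becomes when it is extended by $D$ letters.

Its denominator is positive, because it counts $(q,t+D)$. Also $\rho_D(q,t)\ge1$. Indeed, if $U(q,t+D)$ ends at $q'+i$ with $i\in[0,2D)$, then $U(q,t)$ ends at $q'+i-D$, and $i-D\in[-D,D)$.

The next lemma says that widening the window has little effect on average.

**Lemma 9.**

$$\sum_{(q,t)\in\Gamma\times[0,D)}\log\frac{\nu_D(U(q,t))}{\mu_D(U(q,t))}\le4\kappa D.$$

*Proof.* The denominators are positive, since $\mu_D(U(q,t))$ counts $(q,t)$.

Fix $\theta\ge1$. Call $(q,t)$ *bad* if $\nu_D(U(q,t))>\theta\,\mu_D(U(q,t))$. Let $w_1,\dots,w_m$ be the suffix-minimal words among the words $U(q,t)$ of bad pairs.

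For each bad pair $(q,t)$, some $w_j$ ends at $q+t$, so the pair is counted by $\mu_D(w_j)$. By (1), the number of bad pairs is at most

$$\sum_j\mu_D(w_j)\le\frac1\theta\sum_j\nu_D(w_j)\le\frac{3\kappa D}{\theta}.$$

There are $\kappa D$ pairs in all. Taking $\theta=2^\tau$ and integrating over $\tau$, the sum in the lemma is at most

$$\kappa D\int_0^\infty\min\{1,3\cdot2^{-\tau}\}\,d\tau=\kappa D\Big(\log3+\frac1{\ln2}\Big)<4\kappa D.\qquad∎$$

**Proposition 10.** $\displaystyle\sum_{D\in\mathcal D}\frac{\Lambda_D}{D}\le2\kappa\log\kappa+8\kappa|\mathcal D|$.

*Proof.* In this proof, unlabelled sums range over $(q,t)\in\Gamma\times[0,D)$. Define the potential

$$\Phi_D=\frac1D\sum\log\mu_D(U(q,t))\ \ge\ 0.$$

Since $U(q,0)=\varepsilon$, we have $\Phi_1=\kappa\log\kappa$.

Split the range $[0,2D)$ in the definition of $\Phi_{2D}$ into two halves:

$$
\begin{aligned}
2D\,\Phi_{2D}&=\sum\log\mu_{2D}(U(q,t))+\sum\log\mu_{2D}(U(q,t+D))\\
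&\le2\sum\log\nu_D(U(q,t))-\Lambda_D\\
&\le2D\,\Phi_D+8\kappa D-\Lambda_D .
\end{aligned}
$$

The second line uses $\mu_{2D}\le\nu_D$ on the first sum and the definition of $\Lambda_D$ on the second. The third line uses Lemma 9.

Thus $\Lambda_D/D\le2(\Phi_D-\Phi_{2D})+8\kappa$, and the sum over $D\in\mathcal D$ telescopes. ∎

Reversing every word of $\mathcal T$ turns $\Gamma$ into an attractor of the reversed collection. Let $\bar\rho_D$ and $\bar\Lambda_D$ be the corresponding quantities for that collection. Proposition 10 applies to them as well. Reversal exchanges the lexicographic and co-lexicographic orders, so it transposes $P_D$ and exchanges the roles of $I$ and $J$.

## 6. Covering the grid, and the proof of Theorem 4

Fix $D$. Let $H(M)$ be the number of pairs $(q,t)\in\Gamma\times[0,D)$ with $\rho_D(q,t)>\sqrt M$. Define $\bar H(M)$ in the same way from $\bar\rho_D$.

**Lemma 11.** For $2\le M<N$,

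$$B_{P_D}(M)\le9\big(H(M)+\bar H(M)\big)+\frac{108\,\kappa D}{\sqrt M}.$$

*Proof.* For $(q,t)\in\Gamma\times[0,D)$, let $\pi(q,t)=(x(u'),y(v'))$, where $u'\in F_D$ ends at $q+t$ and $v'$ consists of the next $D$ letters.

Call $(q,t)$ a *left pair* if $|I(U(q,t))|>M$. In that case call $\pi(q,t)$ a *left witness*. The *right witnesses* are the transposes of the left witnesses of the reversed collection.

**Step 1: every point is near a witness.** Take $(x(u),y(v))\in P_D$. Let $\alpha$ be the shortest suffix of $u$ with $|I(\alpha)|\le M$, and let $\beta$ be the shortest prefix of $v$ with $|J(\beta)|\le M$. They exist because $|I(u)|=|J(v)|=1$. They are nonempty because $N>M$.

The factor $\alpha\beta$ has an occurrence containing some $q\in\Gamma$. Suppose first that $q$ lies in the $\alpha$ part. That part then ends at $q+t$ for some $0\le t<|\alpha|$, and $U(q,t)$ is a proper suffix of $\alpha$. By the minimality of $\alpha$, $(q,t)$ is a left pair.

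Both $\pi(q,t)$ and $(x(u),y(v))$ lie in $I(\alpha)\times J(\beta)$. Since $I(\alpha)$ and $J(\beta)$ are intervals of length at most $M$, the two points differ by less than $M$ in each coordinate.

If $q$ lies in the $\beta$ part, the same argument in the reversed collection gives a right witness with this property. So every $M$-box meeting $P_D$ is in the $3\times3$ neighbourhood of a box containing a witness.

**Step 2: the witnesses occupy few boxes.** Left pairs with $\rho_D(q,t)>\sqrt M$ account for at most $H(M)$ boxes. Call the other left pairs *cheap*.

Let $Z_1,\dots,Z_m$ be the suffix-minimal words among the words $U(q,t+D)$ of cheap pairs. Write $Z_j=U_jv_j$ with $|v_j|=D$. Since $Z_j$ comes from a cheap left pair, (2) gives

$$M<|I(U_j)|\le\nu_D(U_j)\le\sqrt M\,\mu_{2D}(Z_j).\tag{3}$$

Let $(q,t)$ be cheap, and choose $j$ such that $Z_j$ is a suffix of $U(q,t+D)$. Then $U_j$ ends at $q+t$, and the next $D$ letters are $v_j$. So $\pi(q,t)$ lies on the horizontal segment $I(U_j)\times\{y(v_j)\}$.

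By (3), the number of $M$-boxes that this segment meets is at most

$$\frac{|I(U_j)|}{M}+2\le\frac{3|I(U_j)|}{M}\le\frac{3\,\mu_{2D}(Z_j)}{\sqrt M}.$$

By (1) at scale $2D$, we have $\sum_j\mu_{2D}(Z_j)\le2\kappa D$. The left witnesses therefore occupy at most $H(M)+6\kappa D/\sqrt M$ boxes.

Symmetrically, the right witnesses occupy at most $\bar H(M)+6\kappa D/\sqrt M$ boxes. Adding these bounds and multiplying by 9 proves the lemma. ∎

**Proof of Theorem 4.** Choose $\Gamma$ with $\kappa=\gamma^\circ(\mathcal T)$, and fix $D\in\mathcal D$.

A pair $(q,t)$ is counted in $H(M_k)$ exactly when $2^k<2\log\rho_D(q,t)$. The sum of $2^k$ over these $k\ge0$ is at most $4\log\rho_D(q,t)$. Hence

$$\sum_k2^kH(M_k)\le4\Lambda_D,\qquad\sum_k2^k\bar H(M_k)\le4\bar\Lambda_D.$$

Also $\sum_{k\ge0}2^k/\sqrt{M_k}<4$ and $|P_D|\le2\kappa D$. Proposition 7 and Lemma 11 now give

$$\mathrm{Alt}(P_D)\le74\kappa D+144\big(36\Lambda_D+36\bar\Lambda_D+432\kappa D\big).$$

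By Lemma 8,

$$E_D=O\Big(\kappa+\frac{\Lambda_D+\bar\Lambda_D}{D}\Big).$$

Sum over $D\in\mathcal D$, and apply Proposition 10 to the collection and to its reversal:

$$r(\mathcal T)=1+\sum_{D\in\mathcal D}E_D=O(\kappa|\mathcal D|+\kappa\log\kappa)=O(\kappa\log n).\qquad∎$$

## 7. Proof of Corollary 2

The next lemma is the cyclic form of an observation of Kempa and Prezza [15].

**Lemma 12.** $\gamma^\circ(\mathcal T)\le r(\mathcal T)$.

*Proof.* Let $X$ be the sorted set of distinct infinite words $T[p..]$. Each has a well-defined preceding letter, and these letters form $r(\mathcal T)$ runs. Call the first word of each run a *head*. For each head, choose a position $p$ where it starts and put $p-1$ in $\Gamma$.

Let $w$ be a factor of length $\ell\ge1$. Let $\xi_0$ be the smallest word of $X$ beginning with $w$, and let $\xi_i$ be $\xi_0$ with its first $i$ letters removed. If some $\xi_i$ with $1\le i\le\ell$ is a head, with chosen position $p$, then $w$ occurs at $p-i$. This occurrence contains $p-1\in\Gamma$.

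Suppose instead that none of these words is a head. For $1\le i\le\ell$, let $\eta_i$ be the predecessor of $\xi_i$ in $X$. Both are preceded by the letter $w[i]$. So $w[i]\eta_i$ belongs to $X$ and is the predecessor of $\xi_{i-1}=w[i]\xi_i$. Indeed, a word strictly between them would, after removal of its first letter, lie strictly between $\eta_i$ and $\xi_i$.

Applying this for $i=\ell,\dots,1$ shows that $w\eta_\ell\in X$ precedes $\xi_0$. This contradicts the choice of $\xi_0$. ∎

**(a) and (b).** The number $\gamma^\circ$ is unchanged by reversal and does not depend on the alphabet order. Apply Lemma 12 before the change and Theorem 4 after it. Part (a) also holds if an end marker is appended to both $T$ and $T^R$, because the resulting cyclic words are reversals of each other.

For the remaining parts, note two facts. Adding a word to a collection cannot decrease $r$, since the old BWT is a subsequence of the new one. Repeating a word already in the collection does not change $r$.

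**(c).** Consider the collection $\{T,S\}$. Take a smallest attractor of the cyclic word $T$, together with the last position of each piece of $S$. An occurrence in $S$ that avoids these last positions lies inside one piece of length at least two, so it spells a substring of $T$. The chosen set is therefore an attractor of the collection. By Lemma 12 its size is at most $r(T)+k$. Hence

$$r(S)\le r(\{T,S\})=O\big((r(T)+k)\log(n+|S|)\big).$$

One edit corresponds to $k\le3$.

**(d).** The bijective BWT of $T$ is the extended BWT of the collection of its Lyndon factors. Urabe et al. [19] proved that the number $\ell$ of distinct Lyndon factors is less than $4z$.

Form the collection consisting of $T$ and one copy of each distinct Lyndon factor. Its total length is at most $2n$. As in (c), it has an attractor of size at most $\gamma^\circ(T)+\ell=O(z)$. Theorem 4 completes the proof. ∎

## 8. Proof of Theorem 3

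We use three letters $\#<1<2$ and a smaller end marker. In each case below we construct a word of length less than $n$. We then append the end marker and prepend copies of $\#$ to reach length exactly $n$. This adds $O(1)$ to the upper bounds on $z$ and $\gamma$, and it does not affect our lower bounds on $r$.

### Case $k\ge n^{1/10}$

This is the known de Bruijn example. Let $d$ be largest with $2^d\le(k\log n)/4$, so that $d=\Theta(\log n)$. Take a de Bruijn word [7] over $\{1,2\}$ of length $2^d+d-1$, which contains every word of length $d$.

A binary word of length $m$ has $O(m/\log m)$ phrases [16]. So $\gamma\le z=O(2^d/d)=O(k)$.

Every binary word of length $d-1$ occurs preceded by both letters, so its range in the BWT contains a boundary. These ranges are disjoint. Hence $r\ge2^{d-1}=\Omega(k\log n)$.

### Case $k<n^{1/10}$

Put $L=\lceil\log k\rceil+1$ and $h=\lfloor(\log n)/2\rfloor$. Then $2^L=\Theta(k)$ and $h-L=\Omega(\log n)$.

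For $i\ge1$, let $W[i]\in\{1,2\}$ be the least significant nonzero ternary digit of $i$. The prefixes $W_j=W[1..3^j-1]$ satisfy

$$W_0=\varepsilon,\qquad W_{j+1}=W_j\,1\,W_j\,2\,W_j.\tag{4}$$

Extend each tuple $a=(a_0,\dots,a_{L-1})\in\{1,2\}^L$ periodically, so that $a_{i+L}=a_i$. Put $t_j(a)=\sum_{i<j}a_i3^i$, which is less than $3^j$. Our word is

$$W_h\,\#\prod_{a\in\{1,2\}^L}\big(W[1..t_h(a)]\,\#\big),$$

with the product taken in any order. Its length is at most $(2^L+1)3^h=O(n^{0.9})$.

**The bound on $z$.** By (4), $W_h$ can be parsed into at most $4h$ phrases. Each later block is a prefix of $W_h$ followed by one letter. So $z=O(h+2^L)=O(\log n+k)$.

**The bound on $\gamma$.** We claim that the positions $3^{h-1}$, $2\cdot3^{h-1}$ and $(3^h-1)/2$ form an attractor of $W_h$.

Given a nonempty substring, take the least $j$ such that it occurs in $W_{j+1}$. That occurrence contains at least one of the two explicit letters in (4).

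- Suppose it contains exactly one, say $c$. Then it lies in $W_j\,c\,W_j$ and contains the middle letter. Since $W_j$ is both a prefix and a suffix of $W_{h-1}$, the substring has an occurrence containing position $c\cdot3^{h-1}$.
- Suppose it contains both. Then it contains position $(3^{j+1}-1)/2$ of $W_{j+1}$. Embedding $W_i$ as the middle copy in $W_{i+1}$ sends position $(3^i-1)/2$ to $(3^{i+1}-1)/2$. Iterating gives an occurrence containing $(3^h-1)/2$.

This proves the claim. Adding the $2^L+1$ separators gives an attractor of the whole word, so $\gamma=O(k)$.

**The bound on $r$.** Fix $a$ and $L\le j<h$. The number $i=t_h(a)-t_j(a)$ is a multiple of $3^j$ whose least significant nonzero digit is $a_j$. So $W[i]=a_j$ and $W[i+1..t_h(a)]=W[1..t_j(a)]$. The text therefore has a suffix that begins with $W[1..t_j(a)]\,\#$ and is preceded by $a_j$.

Since $\#$ is smaller than 1 and 2, these suffixes are sorted by the value $t_j(a)$. This value has exactly $j$ ternary digits. So the suffixes are sorted first by $j$, and then by the tuple $(a_{j-1},\dots,a_{j-L})$.

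For fixed $j$, this tuple takes each value in $\{1,2\}^L$ exactly once. Its last entry $a_{j-L}=a_j$ therefore alternates $1,2,1,2,\dots$ in sorted order.

The BWT thus contains an alternating subsequence of length $(h-L)2^L$. Hence $r=\Omega(k\log n)$. ∎
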